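\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,array}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\Lc}{\mathcal L}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\conv}{conv}

\title[Isomorphic $p$-Brunn--Minkowski inequalities]{On isomorphic $p$-Brunn--Minkowski and strong Brascamp--Lieb inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every symmetric convex body in $\R^n$ lies within a universal Banach--Mazur distance of a body satisfying the local $p$-Brunn--Minkowski inequality with $p=-n/40$. The order $n$ is the best possible. The exponents previously available in this generality, including the exponent $p=0$ of the log-Brunn--Minkowski inequality, stay bounded as $n\to\infty$. Equivalently, every norm can be changed by a universal factor so that its powers of order $\alpha\ge 41$ satisfy the Brascamp--Lieb inequality for even functions with the sharp constant $1-\frac1\alpha$. The proof combines a third-order Bochner formula on the sphere with an extremal problem of Blaschke--Santal\'o type.
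\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a probability measure on $\R^n$ with density proportional to $e^{-\Phi}$, where $D^2\Phi>0$. By a theorem of Brascamp and Lieb \cite{BrLi}, the inequality
\begin{equation}\label{BL}
\Var_\mu f\le C_\mu\int_{\R^n}\langle (D^2\Phi)^{-1}\nabla f,\nabla f\rangle\,d\mu
\end{equation}
holds with $C_\mu=1$. Equality is attained at the partial derivatives of $\Phi$. For even $\Phi$ these are odd, so one may hope for a \emph{strong} Brascamp--Lieb inequality: (\ref{BL}) for even $f$, with a constant $C_\mu<1$ which does not depend on the dimension. If $\Phi$ is $\alpha$-homogeneous, the test function $f=\Phi$ shows that $C_\mu\ge 1-\frac1\alpha$.

The geometric counterpart of this question is the $p$-Brunn--Minkowski problem. For symmetric convex bodies $K_0,K_1$, let $K_t$ be the largest body whose support function is at most $((1-t)h_{K_0}^p+th_{K_1}^p)^{1/p}$. One asks whether
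\begin{equation}\label{pBM}
|K_t|\ge\bigl((1-t)|K_0|^{p/n}+t|K_1|^{p/n}\bigr)^{n/p},\qquad t\in[0,1].
\end{equation}
The case $p=1$ is the Brunn--Minkowski inequality, and the statement gets stronger as $p$ decreases. The limiting case $p=0$ is the log-Brunn--Minkowski inequality, conjectured by B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ}.

Throughout, $n\ge2$. We call a body $K$ \emph{smooth} if $h=h_K$ belongs to $C^\infty(\Sp)$ and $D^2h=h\cdot I+\nabla^2_{\Sp}h$ is positive definite. The cone measure $\nu_K$ is the probability measure $h\,dS_K/(n|K|)$ on $\Sp$, where $S_K$ is the surface area measure. For smooth bodies $dS_K=\det D^2h\,d\theta$. The second variation of (\ref{pBM}) leads to the following notion (see Colesanti--Livshyts--Marsiglietti \cite{CLM} and Kolesnikov--Milman \cite{KM}).

\begin{definition}
A smooth symmetric convex body $K$ satisfies the local $p$-Brunn--Minkowski inequality if, for all smooth even $u$,
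\begin{equation}\label{local}
(n-p)\Var_{\nu_K}u\le\int_{\Sp}\langle h(D^2h)^{-1}\nabla_{\Sp}u,\nabla_{\Sp}u\rangle\,d\nu_K .
\end{equation}
\end{definition}

Kolesnikov, Livshyts and Rotem \cite[Theorems 1.4 and 3.3]{KLR} proved that the two questions are the same. Namely, for $\alpha>1$ and $\Phi=\frac1\alpha\|x\|_K^\alpha$,
\begin{equation}\label{equiv}
\text{(\ref{BL}) holds for even $f$ with } C_\mu=1-\tfrac1\alpha
\quad\Longleftrightarrow\quad
\text{(\ref{local}) holds with } p=-\tfrac{n}{\alpha-1}.
\end{equation}
Dimension-free constants in (\ref{BL}) therefore correspond to negative $p$ \textbf{of order $n$}.

We recall what is known. Kolesnikov and Milman \cite{KM} proved (\ref{local}) for all $K$ when $p$ is close to $1$. The passage from (\ref{local}) to (\ref{pBM}) for $p\ge0$ is due to Chen--Huang--Li--Liu \cite{CHLL} and Putterman \cite{Putt}. Van Handel \cite{Handel} reached $p=0$ for zonoids. A proof of the log-Brunn--Minkowski conjecture appeared recently in the preprint \cite{OAI} of OpenAI, and Liu, Sun and Xiong \cite{LSX} extended it to centered bodies and described the equality cases. No negative $p$ is valid for all bodies, as one sees near the cube, and $p=0$ corresponds to $\alpha=\infty$ in (\ref{equiv}). In the opposite direction, E.~Milman \cite{Mil-iso} showed that (\ref{local}) never holds with $p<-n$, and holds with $p=-n$ exactly for ellipsoids. Exponents of order $-n$ have been obtained for special bodies: for $l_n^q$-balls \cite{CKLR,KLR}, and under curvature pinching \cite{Mil-ca,IM,KLR}, which forces the body to be at a bounded distance from an ellipsoid.

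The closest predecessor of our work is the isomorphic theorem of E.~Milman \cite{Mil-ca}. If $K$ is at Banach--Mazur distance $D$ from the Euclidean ball, he finds a body within distance $d$ of $K$ for which $p$ is of order $-nd^2/D^2$. His conclusion includes the global even $L^p$-Minkowski inequality. For the cube $D=\sqrt n$, so a bounded distortion gives a bounded $p$, while $p$ of order $-n$ needs a distortion of order $\sqrt n$. Our main result is that, for the local inequality, a universal distortion is enough.

\begin{theorem}\label{main}
There is a universal constant $C$ with the following property. For every $n\ge2$ and every symmetric convex body $K\subset\R^n$ there is a smooth symmetric convex body $\widetilde K$ such that
$$
K\subset\widetilde K\subset CK
$$
and $\widetilde K$ satisfies the local $p$-Brunn--Minkowski inequality with $p=-\frac n{40}$.
\end{theorem}

By \cite{Mil-iso}, this exponent is optimal up to the factor $40$. Together with (\ref{equiv}), the theorem shows that the isomorphic type of a normed space is never an obstacle to the strong Brascamp--Lieb inequality.

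\begin{corollary}\label{maincor}
For every norm $\|\cdot\|$ on $\R^n$ there is a norm $\phi$ with $\frac1C\|\cdot\|\le\phi\le\|\cdot\|$ such that, for all $\alpha\ge41$, the probability measure $\mu$ with potential $\Phi=\frac1\alpha\phi^\alpha$ satisfies
$$
\Var_\mu f\le\Bigl(1-\frac1\alpha\Bigr)\int_{\R^n}\langle (D^2\Phi)^{-1}\nabla f,\nabla f\rangle\,d\mu
$$
for all smooth even $f\in L^2(\mu)$. The constant $1-\frac1\alpha$ is sharp.
\end{corollary}

The table compares these statements.

\begin{center}
\begin{tabular}{|m{7.6cm}|m{2.9cm}|m{3.2cm}|}
\hline
Symmetric bodies & Exponent $p$ & Homogeneity $\alpha$\\
\hline
Ellipsoids & $-n$ & $2$\\
\hline
$l_n^q$-balls, $q\ge2$ \cite{KLR} & $-n/(q-1)$ & $q$\\
\hline
All \cite{OAI} & $0$ & $\infty$\\
\hline
All, up to bounded distortion \cite{Mil-ca} & bounded & of order $n$\\
\hline
All, up to bounded distortion (this paper) & $-n/40$ & $41$\\
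\hline
\end{tabular}
\end{center}

The first ingredient of the proof is a sufficient condition for (\ref{local}) which makes no reference to a Euclidean structure. Consider the centro-affine metric and Hessian
\begin{equation}\label{defs}
g=\frac{D^2h}{h},\qquad \Hess^*u=\frac{D^2(hu)}{h}-u\,g,
\end{equation}
and the function
$$
\kappa=h^{n+1}\det D^2h,
$$
which is constant for ellipsoids. A pinching condition restricts every principal curvature. We need only a one-sided bound on the Hessian of the scalar function $\log\kappa$.

\begin{theorem}\label{crit}
Let $K$ be a smooth symmetric convex body with $\Hess^*\log\kappa\le\rho\,g$ for a constant $0\le\rho<2n-4$. Then $K$ satisfies the local $p$-Brunn--Minkowski inequality with
$$
p=2+\frac\rho2-\sqrt{\frac{\rho^2}4+\Bigl(n-2-\frac\rho2\Bigr)^2}.
$$
\end{theorem}

For ellipsoids this gives $p=4-n$, which is sharp up to the additive constant. For $\rho=n$ it still gives $p\sim-\frac{\sqrt2-1}{2}\,n$. The proof, in Sections \ref{secBoch} and \ref{secEig}, rests on a Bochner formula involving three derivatives of the test function. That formula is an adaptation to the sphere of the tensor calculation in moment coordinates from \cite{OAI} (see also \cite{LSX}). We apply it to the centro-affine structure of \cite{Mil-ca}. The log-Brunn--Minkowski inequality itself is not used.

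The second ingredient, in Section \ref{secConstr}, produces bodies with such a curvature bound. Given $L$, we maximize the measure of the polar body $K^\circ$ with respect to $e^{-\gamma nh_L(y)}dy$ among bodies with $|K|=|L|$. A maximizer satisfies $\Hess^*\log\kappa\le\rho\,g$ with the function $\rho=\gamma nh_L/h_K$. It stays at a bounded distance from $L$ when $\gamma>1$, while Theorem \ref{crit} tolerates $\rho$ up to about $2n$. The proof takes place between these two thresholds. After a bounded number of repetitions of the construction, $\rho\le1.2n$ outside a set of exponentially small measure and $\rho\le 3.3n$ everywhere, and this turns out to be sufficient. The idea of repeating an operation which increases the volume product appears in Ivaki's work on curvature images \cite{Ivaki}. The isomorphic point of view goes back to Klartag's work on the slicing problem \cite{Klartag-iso}.

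In the last section we run the Bochner argument in $\R^n$. Let $\Phi^*$ be the Legendre transform of $\Phi$, and let $\mu^*=e^{-W}dy$ be the image of $\mu$ under $\nabla\Phi$, that is, the moment measure of \cite{CK,Klartag-mm}.

\begin{theorem}\label{eucl}
Let $\Phi\in C^\infty(\R^n)$ have a bounded positive definite Hessian, and let $\nabla\Phi(\R^n)=\R^n$. Assume that $W-a\Phi^*$ is convex for some $a\in(-1,1]$. Then (\ref{BL}) holds with
$$
\frac1{C_\mu}=\Lambda(a):=\frac{1+a}2+\sqrt{\frac{1+a^2}2}
$$
for all smooth $f\in L^2(\mu)$ with $\int f\,\nabla\Phi\,d\mu=0$. In particular, it holds for even $f$ when $\Phi$ is even.
\end{theorem}

Thus log-concavity of $\mu^*$ gives $C_\mu=2(\sqrt2-1)$, and $a=1$ gives the sharp Gaussian value $\frac12$.

\begin{remark}\rm
Theorem \ref{main} concerns the local inequality. We do not prove that $\widetilde K$ satisfies the global $L^p$-Minkowski inequality, or the weighted Blaschke--Santal\'o inequality of \cite{CKLR}, with the same $p$. The constant $C$ given by the proof is large. We do not know whether one can take $p=-(1-\varepsilon)n$ with $C=C(\varepsilon)$, or $C=1+\varepsilon$ with $p=-c(\varepsilon)n$.
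\end{remark}

\section{A Bochner formula of third order}\label{secBoch}

We treat the sphere and the Euclidean space together. Let $g$ be a Riemannian metric on an $m$-dimensional manifold without boundary, with Levi-Civita connection $\nabla$. In this section and the next, gradients, traces and norms refer to $g$, and components are taken in an orthonormal frame.

{\bf Assumptions:} $\nabla^*$ is a torsion-free connection, the tensor $\nabla^*g$ is totally symmetric, and the curvature of $\nabla^*$ is
\begin{equation}\label{Rstar}
R^*(X,Y)Z=\sigma\bigl(g(Y,Z)X-g(X,Z)Y\bigr),\qquad\sigma\in\{0,1\}.
\end{equation}

Then $\nabla^*=\nabla+A$, where $A=-\frac12\nabla^*g$. For a vector $v$ and a symmetric tensor $M$ we write
$$
A(v)_{ij}=\sum_kA_{ijk}v_k,\qquad (A:M)_k=\sum_{i,j}A_{ijk}M_{ij},\qquad T=A:g .
$$
Note that $\nabla^*{\rm vol}_g=-T\otimes{\rm vol}_g$. Fix a measure $\nu=e^{-F}{\rm vol}_g$ with smooth $F$, and put
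$$
\Lc u=\Tr\nabla^2u-\langle\nabla F,\nabla u\rangle,\qquad
\delta M=\dv M-M\nabla F,\qquad
H=\nabla^2F-A(T).
$$
To a function $u$ we attach the symmetric tensors
$$
\Hess^*u=\nabla^2u-A(\nabla u),\qquad M_u=\Hess^*u+\sigma ug,\qquad N_u=\nabla^2u+A(\nabla u).
$$
The first of them is the Hessian of $u$ with respect to $\nabla^*$.

\begin{lemma}\label{boch}
Let $u$ be smooth and compactly supported, and let $M=M_u$. Then
\begin{gather}
\delta M+A:M=\nabla\Tr M-M(\nabla F-T),\label{b1}\\
\int(\Lc u)^2d\nu=\int\Bigl(\frac{|N_u|^2+|\Hess^*u|^2}2+\sigma(m-1)|\nabla u|^2+H(\nabla u,\nabla u)\Bigr)d\nu,\label{b2}\\
\int\bigl(|\delta M|^2-|A:M|^2\bigr)d\nu=\int\Bigl(|\nabla M|^2+\sigma\bigl(m|M|^2-(\Tr M)^2\bigr)+\langle H,M^2\rangle\Bigr)d\nu.\label{b3}
\end{gather}
\end{lemma}

\begin{proof}
The curvatures of the two connections are related by
$$
R^*(X,Y)=R(X,Y)+[A(X),A(Y)]+(\nabla_XA)(Y)-(\nabla_YA)(X).
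$$
The last two operators are symmetric and the others are skew-symmetric. Hence $R(X,Y)=R^*(X,Y)-[A(X),A(Y)]$, and the sectional curvatures of $g$ are
\begin{equation}\label{sec}
{\rm sec}_{ij}=\sigma-\sum_k\bigl(A_{iik}A_{jjk}-A_{ijk}^2\bigr),\qquad i\ne j.
\end{equation}
The sum in (\ref{sec}) vanishes for $i=j$. Summing over $j$, we obtain
$$
({\rm Ric}+\nabla^2F)(v,v)=\sigma(m-1)|v|^2+|A(v)|^2+H(v,v).
$$
Now (\ref{b2}) follows from the parallelogram identity and the usual Bochner formula
$$
\int(\Lc u)^2d\nu=\int\bigl(|\nabla^2u|^2+({\rm Ric}+\nabla^2F)(\nabla u,\nabla u)\bigr)d\nu.
$$

Next, the Ricci identity and (\ref{Rstar}) give
$$
(\nabla^*_X\Hess^*u)(Y,Z)-(\nabla^*_Y\Hess^*u)(X,Z)=-\sigma\bigl(du(X)g(Y,Z)-du(Y)g(X,Z)\bigr).
$$
The term $\sigma ug$ cancels the right-hand side, so $\nabla^*M$ is totally symmetric. At a given point choose the frame so that $M={\rm diag}(q_1,\dots,q_m)$. Since $\nabla^*_kM_{ij}=\nabla_kM_{ij}-A_{ijk}(q_i+q_j)$, the symmetry means that
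\begin{equation}\label{codazzi}
\nabla_kM_{ij}-\nabla_iM_{kj}=A_{ijk}(q_i-q_k).
\end{equation}
Taking $j=i$ and summing, we get $\nabla\Tr M-\dv M=A:M-MT$, which is (\ref{b1}). Squaring (\ref{codazzi}) and summing, we get
\begin{equation}\label{cross}
\sum_{i,j,k}\nabla_kM_{ij}\nabla_iM_{kj}=|\nabla M|^2-\frac12\sum_{i,j,k}A_{ijk}^2(q_i-q_j)^2 .
\end{equation}

Every symmetric tensor satisfies the classical commutation identity
$$
\sum_{i,j,k}M_{kj}(\nabla_i\nabla_k-\nabla_k\nabla_i)M_{ij}=\frac12\sum_{i\neq j}{\rm sec}_{ij}(q_i-q_j)^2 .
$$
We write $\int|\delta M|^2d\nu=-\int\sum_{j,k} M_{kj}\nabla_k(\delta M)_j\,d\nu$, commute the derivatives, and integrate by parts once more. This yields
\begin{equation}\label{weitz}
\int|\delta M|^2d\nu=\int\Bigl(\sum_{i,j,k}\nabla_kM_{ij}\nabla_iM_{kj}+\frac12\sum_{i\ne j}{\rm sec}_{ij}(q_i-q_j)^2+\langle\nabla^2F,M^2\rangle\Bigr)d\nu .
\end{equation}
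By (\ref{sec}), the middle term equals
$$
\sigma\bigl(m|M|^2-(\Tr M)^2\bigr)-\langle A(T),M^2\rangle+|A:M|^2+\frac12\sum_{i,j,k}A_{ijk}^2(q_i-q_j)^2 .
$$
The last sum cancels the one in (\ref{cross}), and (\ref{weitz}) becomes (\ref{b3}).
\end{proof}

In both of our applications the right-hand side of (\ref{b1}) is a gradient.

\begin{corollary}\label{bochcor}
Assume in addition that $\delta M+A:M=\nabla w$. Then
\begin{gather}
\int\langle M,\Hess^*u\rangle\,d\nu=\int w\,\Lc u\,d\nu,\label{c1}\\
-\int\langle N_w,M\rangle\,d\nu=\int\Bigl(|\nabla M|^2+\sigma\bigl(m|M|^2-(\Tr M)^2\bigr)+\langle H,M^2\rangle\Bigr)d\nu.\label{c2}
\end{gather}
\end{corollary}

\begin{proof}
Integrate by parts. The left-hand side of (\ref{c1}) equals
$$
-\int\langle\delta M+A:M,\nabla u\rangle\, d\nu=-\int\langle\nabla w,\nabla u\rangle\, d\nu=\int w\,\Lc u\,d\nu.
$$
The left-hand side of (\ref{c2}) equals
$$
\int\langle\nabla w,\delta M-A:M\rangle\, d\nu=\int\bigl(|\delta M|^2-|A:M|^2\bigr)d\nu,
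$$
and we apply (\ref{b3}).
\end{proof}

\section{Eigenvalues of the Hilbert operator}\label{secEig}

Let $K$ be a smooth symmetric convex body, $m=n-1$, and $g=D^2h/h$. We check that Section \ref{secBoch} applies; the facts in this paragraph are standard (see \cite{Mil-ca}). If $\nabla^0$ is the connection of the round sphere, set
$$
\nabla^*_XY=\nabla^0_XY-X(\log h)\,Y-Y(\log h)\,X .
$$
The Hessian of $\nabla^*$ is the one in (\ref{defs}), and the measure $h^{-n}d\theta$ is $\nabla^*$-parallel. Since $D^2$ annihilates linear functions, the map $\xi(\theta)=\theta/h(\theta)$ satisfies $\Hess^*\xi=-g\,\xi$. Differentiate this identity and antisymmetrize. The component along $\xi$ shows that $\nabla^*g$ is totally symmetric, and the tangential component is (\ref{Rstar}) with $\sigma=1$.

We have ${\rm vol}_g=\kappa^{1/2}h^{-n}d\theta$, and therefore $T=-\frac12\nabla\log\kappa$. The cone measure $\nu=\nu_K$ is proportional to $\kappa h^{-n}d\theta=\kappa^{1/2}{\rm vol}_g$. Consequently,
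\begin{equation}\label{sphere}
\nabla F=T,\qquad H=-\frac12\Hess^*\log\kappa,\qquad \Lc u=\Tr\Hess^*u .
\end{equation}
By (\ref{b1}), Corollary \ref{bochcor} applies with $w=\Tr M_u=\Lc u+mu$.

The operator $\Lc$ is the Hilbert operator of $K$, and its Dirichlet form is the right-hand side of (\ref{local}). By Hilbert's theorem (see \cite[Section 5]{KM}), the first nonzero eigenvalue of $-\Lc$ is $n-1$, and its eigenfunctions are the odd functions $\langle\theta,v\rangle/h$. In particular,
\begin{equation}\label{hilbert}
(n-1)\Var_\nu f\le\int|\nabla f|^2d\nu
\end{equation}
for all Lipschitz $f$. The first nonzero even eigenvalue $\lambda$ is larger than $n-1$, and (\ref{local}) holds if and only if $p\ge n-\lambda$.

\begin{proposition}\label{gap}
Assume that $\Hess^*\log\kappa\le\rho\,g$, where $\rho$ is a continuous function with values in $[0,\rho_{\max}]$. Let $\beta>0$ be such that
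\begin{equation}\label{schr}
\int\Bigl(|\nabla f|^2+\Bigl(n-2-\frac\rho2\Bigr)f^2\Bigr)d\nu\ge\beta\int f^2d\nu
\end{equation}
for all Lipschitz $f$. Then $\ell=\lambda-n+2$ satisfies $\ell(\ell+\rho_{\max})\ge\beta^2$.
\end{proposition}

\begin{proof}
Let $\Lc u=-\lambda u$ and $\int u^2d\nu=1$. Then $M=M_u$ has trace $w=-(\lambda-m)u$. By (\ref{c1}),
\begin{equation}\label{normM}
\int|M|^2d\nu=\int w(\Lc u+u)\,d\nu=(\lambda-m)(\lambda-1)\ge(\lambda-m)^2=\int w^2d\nu .
\end{equation}
Since $|\Hess^*u|^2=|M|^2-2uw+mu^2$, we get $\int|\Hess^*u|^2d\nu=\lambda\ell$. Also $\lambda^2-(m-1)\lambda=\lambda\ell$, and $H\ge-\frac\rho2g$ by (\ref{sphere}). Hence (\ref{b2}) gives
\begin{equation}\label{normN}
\int|N_u|^2d\nu=\lambda\ell-2\int H(\nabla u,\nabla u)\,d\nu\le\lambda(\ell+\rho_{\max}).
\end{equation}
The function $|M|$ is Lipschitz and $\bigl|\nabla|M|\bigr|\le|\nabla M|$ almost everywhere. From (\ref{c2}), (\ref{normM}) and (\ref{schr}) we obtain
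$$
(\lambda-m)\int\langle N_u,M\rangle\,d\nu\ge\int\Bigl(\bigl|\nabla|M|\bigr|^2+\Bigl(m-1-\frac\rho2\Bigr)|M|^2\Bigr)d\nu\ge\beta\int|M|^2d\nu .
$$
By the Cauchy--Schwarz inequality, (\ref{normM}) and (\ref{normN}),
$$
\beta^2\le\frac{\lambda(\lambda-m)}{\lambda-1}\,(\ell+\rho_{\max}).
$$
It remains to note that $\frac{\lambda(\lambda-m)}{\lambda-1}=\lambda-m+\frac{\lambda-m}{\lambda-1}\le\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
For constant $\rho$, condition (\ref{schr}) holds with $\beta=n-2-\frac\rho2$. Solve the quadratic inequality for $\ell>0$ and use $n-\lambda=2-\ell$.
\end{proof}

Thanks to the gradient term in (\ref{schr}), $\rho$ may exceed $2n$ on a small set. We use the criterion in the following form.

\begin{corollary}\label{gapcor}
Let $n\ge1000$ and $\Hess^*\log\kappa\le\rho\,g$, where $\rho$ is continuous and
$$
0\le\rho\le3.3\,n,\qquad \nu\{\rho>1.2\,n\}\le10^{-6}.
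$$
Then $K$ satisfies the local $p$-Brunn--Minkowski inequality with $p=-\frac n{40}$.
\end{corollary}

\begin{proof}
Let $E=\{\rho>1.2n\}$ and $\int f^2d\nu=1$. By the triangle inequality in $L^2(E,\nu)$,
$$
\int_Ef^2d\nu\le\bigl(\sqrt{\Var_\nu f}+\sqrt{\nu(E)}\bigr)^2\le\Var_\nu f+0.003 .
$$
Hence (\ref{hilbert}) gives $\int|\nabla f|^2d\nu\ge(n-1)\int_Ef^2d\nu-0.003\,n$. The left-hand side of (\ref{schr}) is therefore at least
$$
(0.35\,n-3)\int_Ef^2d\nu+(0.4\,n-2)\int_{\Sp\setminus E}f^2d\nu-0.003\,n\ge\frac n3 .
$$
Proposition \ref{gap} yields $\ell(\ell+3.3n)\ge n^2/9$, that is, $\ell\ge n/30$. Thus $n-\lambda\le2-\frac n{30}\le-\frac n{40}$.
\end{proof}

\section{Renorming via a Blaschke--Santal\'o problem}\label{secConstr}

\subsection{The extremal problem}

Fix the constants
$$
\gamma=\frac{21}{20},\qquad b=\gamma-1-\log\gamma>0 .
$$
Let $L$ be a smooth symmetric convex body, and consider the log-concave probability measure
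$$
\tau=\frac1Z\,e^{-\gamma nh_L(y)}dy
$$
on $\R^n$. For a symmetric convex body $K$ we put
$$
\varepsilon(K)=1-\tau(K^\circ),\qquad \rho_K=\gamma n\,\frac{h_L}{h_K}.
$$
We minimize $\varepsilon(K)$ among symmetric convex bodies with $|K|=|L|$.

\begin{lemma}\label{exist}
A minimizer $K$ exists. It is smooth, it satisfies $K\subset\frac\gamma bL$ and $\varepsilon(K)\le e^{-bn}$, and its cone measure is
\begin{equation}\label{EL}
\nu_K=\frac1I\,e^{-\rho_K}h_K^{-n}d\theta,\qquad I=\int_{\Sp}e^{-\rho_K}h_K^{-n}d\theta .
\end{equation}
Moreover, $\Hess^*\log\kappa\le\rho_K\,g$, where $\Hess^*$, $\kappa$ and $g$ refer to $K$.
\end{lemma}

\begin{proof}
Under $\tau$, the function $\gamma nh_L$ is distributed as a sum of $n$ independent standard exponential variables. Chernoff's bound gives $\varepsilon(L)\le e^{-bn}$.

Let $K$ be any symmetric convex body and $\theta\in\Sp$. Put $y_0=\theta/h_K(\theta)$ and choose $x\in K$ with $\langle x,y_0\rangle=1$. Then $K^\circ\subset\{y:|\langle x,y\rangle|\le1\}$. Since $h_L$ is even and subadditive,
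$$
\varepsilon(K)\ge\frac2Z\int_{\langle x,y\rangle>0}e^{-\gamma nh_L(y+y_0)}dy\ge e^{-\gamma nh_L(y_0)}=e^{-\rho_K(\theta)} .
$$
So $\varepsilon(K)\le\varepsilon(L)$ implies $\rho_K\ge bn$ everywhere, which means $K\subset\frac\gamma bL$. As the volume is fixed, Blaschke's selection theorem provides a minimizer $K$. Let $h=h_K$.

In polar coordinates $\tau(K^\circ)=J(h)$, where the functional
$$
J(h)=\frac1Z\int_{\Sp}\int_0^{1/h(\theta)}s^{n-1}e^{-\gamma nsh_L(\theta)}ds\,d\theta
$$
is decreasing in $h$. For an even continuous $f$, let $K_t$ be the largest body with support function at most $he^{tf}$, and let $c_t=(|K|/|K_t|)^{1/n}$. By Aleksandrov's variational lemma \cite[Lemma 7.5.3]{Sch}, $\frac{d}{dt}c_t|_{t=0}=-\int f\,d\nu_K$. We have
$$
J(c_the^{tf})\le J(h_{c_tK_t})\le J(h),
$$
with equality at $t=0$. Differentiating the left-hand side at $t=0$, we get
$$
\int_{\Sp}\Bigl(f-\int f\,d\nu_K\Bigr)e^{-\rho_K}h^{-n}d\theta=0 .
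$$
Both measures in (\ref{EL}) are even, so this proves (\ref{EL}).

Thus $S_K$ has the positive Lipschitz density $c\,h^{-n-1}e^{-\gamma nh_L/h}$ for some constant $c>0$. Caffarelli's regularity theory for the Minkowski problem \cite{Caf} shows that $h\in C^{2,s}$ for some $s>0$. Then $D^2h>0$, because its determinant is positive, and Schauder estimates give $h\in C^\infty$.

The equation now reads $\log\kappa=\log c-\rho_K$. By (\ref{defs}) and the convexity of $L$,
$$
\Hess^*\log\kappa=\rho_K\,g-\frac{D^2(h\rho_K)}h=\rho_K\,g-\gamma n\frac{D^2h_L}h\le\rho_K\,g .\qedhere
$$
\end{proof}

\subsection{Estimates for the minimizer}

We bound $\rho_K$ from above, first in measure and then pointwise. The second step uses the fact that the cone measure cannot be too small on a cap.

\begin{lemma}\label{cap}
For every symmetric convex body $K$ and every $x\in\partial K$,
$$
\nu_K\Bigl\{\theta:\langle x,\theta\rangle\ge\frac23h_K(\theta)\Bigr\}\ge3^{-n}.
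$$
\end{lemma}

\begin{proof}
The body $K'=\conv(K\cup\{\frac32x\})$ contains $x+\frac13K$. Half of the volume of the latter set lies beyond a supporting hyperplane of $K$ at $x$. Hence $|K'\setminus K|\ge\frac12\,3^{-n}|K|$.

On the other hand, $K'\setminus K$ is the cone with apex $\frac32x$ over the part of $\partial K$ visible from that point. Therefore
$$
|K'\setminus K|=\frac1n\int\Bigl(\frac32\langle x,\theta\rangle-h_K\Bigr)_+dS_K=|K|\int\Bigl(\frac{3\langle x,\theta\rangle}{2h_K}-1\Bigr)_+d\nu_K .
$$
The last integrand is at most $\frac12$, and it vanishes outside the set in the statement.
\end{proof}

\begin{proposition}\label{est}
Let $K$ be a minimizer from Lemma \ref{exist}, and let $r=(|K^\circ|/|L^\circ|)^{1/n}$. Then $r\ge1$,
\begin{equation}\label{tail}
\nu_K\{\rho_K\ge s\}\le\frac{2\gamma r}b\,e^{\gamma rn-s}\qquad\text{for all }s>0,
\end{equation}
and
\begin{equation}\label{max}
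\max\rho_K\le\frac32\Bigl((\gamma r+\log3)\,n+\log\frac{2\gamma r}b\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
The set $rL^\circ$ has the same volume as $K^\circ$ and is a superlevel set of the density of $\tau$. Hence $\tau(rL^\circ)\ge\tau(K^\circ)\ge\tau(L^\circ)$, so $r\ge1$. Moreover, $\varepsilon=\varepsilon(K)$ satisfies
$$
Z\varepsilon\ge n|L^\circ|\int_r^\infty s^{n-1}e^{-\gamma ns}ds\ge\frac{|L^\circ|\,r^{n-1}}{\gamma}e^{-\gamma rn}=\frac{|K^\circ|}{\gamma r}e^{-\gamma rn}.
$$
We use the dilation inequality of Lov\'asz--Simonovits \cite{LS} and Gu\'edon \cite{Guedon}: for a log-concave probability measure $\tau$, a symmetric convex set $B$ and $t\ge1$,
$$
1-\tau(tB)\le(1-\tau(B))^{\frac{t+1}2}.
$$
Differentiating it at $t=1$ for $B=K^\circ$ and recalling that $\varepsilon\le e^{-bn}$, we get
$$
I=Z\frac d{dt}\Big|_{t=1}\tau(tK^\circ)\ge\frac{Z\varepsilon}2\log\frac1\varepsilon\ge\frac{b}{2\gamma r}\,n|K^\circ|\,e^{-\gamma rn}.
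$$
Since $\int h_K^{-n}d\theta=n|K^\circ|$, equation (\ref{EL}) gives $\nu_K\{\rho_K\ge s\}\le e^{-s}n|K^\circ|/I$. This proves (\ref{tail}).

Let $\rho_{\max}=\max\rho_K$. The body $\frac{\gamma n}{\rho_{\max}}L$ is contained in $K$ and contains a point $x\in\partial K$. For every $\theta$,
$$
\langle x,\theta\rangle\le\frac{\gamma n}{\rho_{\max}}h_L(\theta)=\frac{\rho_K(\theta)}{\rho_{\max}}h_K(\theta).
$$
By Lemma \ref{cap}, $\nu_K\{\rho_K\ge\frac23\rho_{\max}\}\ge3^{-n}$. Comparison with (\ref{tail}) gives (\ref{max}).
\end{proof}

\subsection{Iteration}

Proposition \ref{est} is strong enough for Corollary \ref{gapcor} when $r$ is close to $1$. When it is not, the volume product has grown by an exponential factor, and this can happen only a bounded number of times.

\begin{proof}[Proof of Theorem \ref{main}]
Let $n_0\ge1000$ be a universal constant, specified below. If $n<n_0$, we take for $\widetilde K$ an ellipsoid given by John's theorem. It satisfies (\ref{local}) with $p=-n$, and the distortion is at most $\sqrt{n_0}$. From now on $n\ge n_0$.

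Choose a smooth symmetric body $K_0$ with $K\subset K_0\subset2K$. Given $K_j$, let $K_{j+1}$ be a minimizer from Lemma \ref{exist} for $L=K_j$, and put
$$
r_j=\bigl(|K_{j+1}^\circ|/|K_j^\circ|\bigr)^{1/n}\ge1 .
$$
All the bodies $K_j$ have the same volume. By the Blaschke--Santal\'o inequality and the Bourgain--Milman inequality \cite{BoMi}, there is a universal $B$ such that the volume products of any two symmetric convex bodies in $\R^n$ differ by a factor of at most $B^n$. Hence
\begin{equation}\label{prod}
r_0r_1\cdots r_j\le B\qquad\text{for all }j.
\end{equation}
In particular $r_j\le B$. Lemma \ref{exist} and (\ref{max}) then give a universal $C_1$ such that
\begin{equation}\label{step}
C_1^{-1}K_j\subset K_{j+1}\subset C_1K_j\qquad\text{for all }j.
\end{equation}

Let $j_0$ be the least integer with $(22/21)^{j_0}>B$. By (\ref{prod}), there is $j<j_0$ with $r_j\le\frac{22}{21}$, that is, $\gamma r_j\le1.1$. For the body $K_{j+1}$ and the function $\rho=\gamma nh_{K_j}/h_{K_{j+1}}$, Lemma \ref{exist} and Proposition \ref{est} give $\Hess^*\log\kappa\le\rho\,g$ and
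$$
\nu_{K_{j+1}}\{\rho\ge1.2\,n\}\le\frac{2.2}b\,e^{-n/10},\qquad
\max\rho\le\frac32(1.1+\log3)\,n+\frac32\log\frac{2.2}b .
$$
Note that $\frac32(1.1+\log3)<3.298$. We choose $n_0$ so that, for $n\ge n_0$, the two right-hand sides are at most $10^{-6}$ and $3.3\,n$ respectively. By Corollary \ref{gapcor}, $K_{j+1}$ satisfies (\ref{local}) with $p=-n/40$.

Inequality (\ref{local}) is invariant under dilations of the body. By (\ref{step}), the body $\widetilde K=C_1^{j_0}K_{j+1}$ satisfies $K\subset\widetilde K\subset2C_1^{2j_0}K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Apply Theorem \ref{main} to the unit ball of $\|\cdot\|$ and set $\phi=\|\cdot\|_{\widetilde K}$. For $\alpha\ge41$ we have $-\frac n{\alpha-1}\ge-\frac n{40}$, so (\ref{equiv}) applies.
\end{proof}

\begin{remark}\rm
The renorming can be made to preserve all linear symmetries of $K$. Choose a Euclidean structure in which they are orthogonal, take $K_0$ invariant, and minimize among invariant bodies only. Both measures in (\ref{EL}) are then invariant, so invariant test functions suffice, and the rest of the proof is unchanged. For instance, unconditional norms and unitarily invariant matrix norms can be renormed within their class.
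\end{remark}

\section{The Brascamp--Lieb inequality revisited}

\begin{proof}[Proof of Theorem \ref{eucl}]
We work in the variable $y=\nabla\Phi(x)$ and apply Section \ref{secBoch} with $g=D^2\Phi^*$, $\nu=\mu^*$, $\sigma=0$, and the flat connection $\nabla^*$ of the coordinates $y$. Then $M_u=\Hess^*u$ is the Euclidean Hessian of $u$. For $f=u(\nabla\Phi)$, the integral in (\ref{BL}) is $\int|\nabla u|^2d\nu$. Since $D^2\Phi$ is bounded, the metric $g$ is complete.

Let $\Psi=\Phi(\nabla\Phi^*)=\sum_iy_i\partial_i\Phi^*-\Phi^*$. Its Riemannian gradient is the position vector $y$, and
$$
\Hess^*\Psi=g+\sum_ky_k\partial_kg=g-2A(y).
$$
Up to additive constants, $W=\Psi-\log\det g$ and $F=W+\frac12\log\det g=\frac12(W+\Psi)$. Also $T=-\frac12\nabla\log\det g$. Therefore $\nabla F-T=y$, and
\begin{equation}\label{Heucl}
\Lc u=\Tr M_u-du(y),\qquad H=\Hess^*F+A(y)=\frac{D^2W+g}2\ge\frac{1+a}2\,g .
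\end{equation}
Since $M_u\,y=\nabla(du(y)-u)$, identity (\ref{b1}) shows that Corollary \ref{bochcor} applies with $w=\Lc u+u$.

Write $P=-\Lc$, and denote the scalar product and norm of $L^2(\nu)$ by $(\cdot,\cdot)$ and $\|\cdot\|_2$. For $u\in C_c^\infty(\R^n)$, formulas (\ref{c1}), (\ref{b2}) and (\ref{c2}), combined with (\ref{Heucl}), give in turn
\begin{equation}\label{three}
\|M_u\|_2^2=(u,P(P-1)u),\qquad \|N_u\|_2^2\le(u,P(P-a)u),\qquad \|N_w\|_2\ge\frac{1+a}2\|M_u\|_2 .
\end{equation}
Apply the second relation to $w=-(P-1)u$ in place of $u$. We obtain
$$
(u,Q(P)u)\ge0,\qquad Q(t)=t(t-1)\Bigl((t-1)(t-a)-\frac{(1+a)^2}4\Bigr).
$$
On a complete manifold, all powers of the weighted Laplacian are essentially self-adjoint on $C_c^\infty$ (Chernoff \cite{Chernoff}). Hence $Q\ge0$ on the spectrum of $P$. As $Q<0$ on $(1,\Lambda(a))$, there is no spectrum in this interval.

By the first relation in (\ref{three}), there is no spectrum in $(0,1)$ either. The same relation, applied to compactly supported approximations, shows that every eigenfunction with eigenvalue $0$ or $1$ has zero Hessian and so is affine in $y$. Thus $P\ge\Lambda(a)$ on the orthogonal complement of the affine functions. In the variable $x$, this is the assertion of the theorem.
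\end{proof}

\begin{thebibliography}{99}

\bibitem{BLYZ} K.~J. B\"or\"oczky, E. Lutwak, D. Yang, G. Zhang, \emph{The log-Brunn--Minkowski inequality}, Adv. Math. 231 (2012), 1974--1997.

\bibitem{BoMi} J. Bourgain, V.~D. Milman, \emph{New volume ratio properties for convex symmetric bodies in $\R^n$}, Invent. Math. 88 (1987), 319--340.

\bibitem{BrLi} H.~J. Brascamp, E.~H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

\bibitem{Caf} L.~A. Caffarelli, \emph{A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity}, and \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. 131 (1990), 129--134 and 135--150.

\bibitem{CHLL} S. Chen, Y. Huang, Q.-R. Li, J. Liu, \emph{The $L_p$-Brunn--Minkowski inequality for $p<1$}, Adv. Math. 368 (2020), 107166.

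\bibitem{Chernoff} P.~R. Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. 12 (1973), 401--414.

\bibitem{CKLR} A. Colesanti, A. Kolesnikov, G. Livshyts, L. Rotem, \emph{On weighted Blaschke--Santal\'o and strong Brascamp--Lieb inequalities}, arXiv:2409.11503.

\bibitem{CLM} A. Colesanti, G. Livshyts, A. Marsiglietti, \emph{On the stability of Brunn--Minkowski type inequalities}, J. Funct. Anal. 273 (2017), 1120--1139.

\bibitem{CK} D. Cordero-Erausquin, B. Klartag, \emph{Moment measures}, J. Funct. Anal. 268 (2015), 3834--3866.

\bibitem{Guedon} O. Gu\'edon, \emph{Kahane--Khinchine type inequalities for negative exponent}, Mathematika 46 (1999), 165--173.

\bibitem{Handel} R. van Handel, \emph{The local logarithmic Brunn--Minkowski inequality for zonoids}, in: Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2327, Springer, 2023.

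\bibitem{Ivaki} M.~N. Ivaki, \emph{Iterations of curvature images}, Mathematika 66 (2020), 640--648.

\bibitem{IM} M.~N. Ivaki, E. Milman, \emph{$L^p$-Minkowski problem under curvature pinching}, Int. Math. Res. Not. (2024).

\bibitem{Klartag-iso} B. Klartag, \emph{An isomorphic version of the slicing problem}, J. Funct. Anal. 218 (2005), 372--394.

\bibitem{Klartag-mm} B. Klartag, \emph{Logarithmically-concave moment measures I}, in: Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2116, Springer, 2014.

\bibitem{KLR} A. Kolesnikov, G. Livshyts, L. Rotem, \emph{On $p$-Brunn--Minkowski and Brascamp--Lieb inequalities}, arXiv preprint, July 2025.

\bibitem{KM} A. Kolesnikov, E. Milman, \emph{Local $L^p$-Brunn--Minkowski inequalities for $p<1$}, Mem. Amer. Math. Soc. 277 (2022), no. 1360.

\bibitem{LSX} Y. Liu, Q. Sun, G. Xiong, \emph{The centered logarithmic Brunn--Minkowski inequality}, arXiv:2610.10152.

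\bibitem{LS} L. Lov\'asz, M. Simonovits, \emph{Random walks in a convex body and an improved volume algorithm}, Random Structures Algorithms 4 (1993), 359--412.

\bibitem{Mil-iso} E. Milman, \emph{A sharp centro-affine isospectral inequality of Szeg\H o--Weinberger type and the $L^p$-Minkowski problem}, J. Differential Geom. 127 (2024), 373--408.

\bibitem{Mil-ca} E. Milman, \emph{Centro-affine differential geometry and the log-Minkowski problem}, J. Eur. Math. Soc. 27 (2025), 709--772.

\bibitem{OAI} OpenAI, \emph{The logarithmic Brunn--Minkowski conjecture}, preprint, September 23, 2026, github.com/openai/math.

\bibitem{Putt} E. Putterman, \emph{Equivalence of the local and global versions of the $L^p$-Brunn--Minkowski inequality}, J. Funct. Anal. 280 (2021), 108956.

\bibitem{Sch} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, second edition, Cambridge University Press, 2014.

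\end{thebibliography}

\end{document}
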